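\documentclass[preprint,3p,times]{elsarticle}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\Jr}{\mathrel{\mathcal J}}
\newcommand{\Rr}{\mathrel{\mathcal R}}
\newcommand{\Lr}{\mathrel{\mathcal L}}
\newcommand{\Least}{\mathit{Least}}
\newcommand{\Ex}{\mathit{Ex}}
\newcommand{\Near}{\mathit{Near}}
\newcommand{\Move}{\mathit{Move}}
\newcommand{\Live}{\mathit{Live}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newproof{proof}{Proof}

\begin{document}
\begin{frontmatter}

\title{On star-free expressions of polynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A language is star-free if it can be built from finite languages by concatenation and boolean operations. We ask how long such a description must be when the language is given by an automaton. The published translations come with doubly exponential or larger bounds. We show that, over every fixed alphabet, a star-free language recognized by an $n$-state DFA has a star-free expression of size polynomial in $n$, computable in polynomial time. The size is that of the syntax tree, with no sharing of subexpressions. For counter-free NFAs with at most $n$ states and $n$ letters we obtain size $n^{O(\log n)}$; a superpolynomial lower bound in this case would separate NL from nonuniform $\mathrm{NC}^1$.
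\end{abstract}

\end{frontmatter}

\section{Introduction}
A \emph{star-free expression} over an alphabet $\Sigma$ is built from $\emptyset$, $\eps$ and the letters by the operations
\[
  K\cup L,\qquad K\cap L,\qquad \overline{K},\qquad KL .
\]
Its \emph{size} is the number of nodes of its syntax tree, so a subexpression that is used twice is counted twice. Sch\"utzenberger~\cite{Sch65} proved that a regular language has such an expression if and only if its minimal DFA is counter-free. McNaughton and Papert~\cite{MP71} showed that these are the languages definable in first-order logic.

This paper is about the cost of Sch\"utzenberger's theorem, that is, about the size of the output in the following problem.
\begin{itemize}[leftmargin=*]
  \itemsep0pt
  \item[] \textsc{Name: StarFreeTranslation}
  \item[] \textsc{Input:} a counter-free automaton (DFA or NFA) $\A$
  \item[] \textsc{Output:} a star-free expression for $L(\A)$
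\end{itemize}

\paragraph{Expressions for Piecewise Testable Languages}
Our starting point is the work of Masopust and Thomazo~\cite{MT14}. Motivated by schema languages for XML, they want to turn the automaton of a piecewise testable language into an expression with intersection and complement. They study the least $k$ for which the language is $k$-piecewise testable because it controls the cost of a brute-force translation. They also point out, referring to~\cite{EKSW05}, how little is known about translations into expressions with these operations. Piecewise testable languages are star-free, and we treat the size question for the whole class of star-free languages.

\paragraph{Known Translations}
Classical regular expressions can be exponentially larger than DFAs~\cite{EZ76,GN12}. Even for finite languages over two letters, size $n^{\Omega(\log n)}$ is necessary for some $n$-state DFAs~\cite{GJ08}.

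The classical proofs of Sch\"utzenberger's theorem proceed by induction on the transition monoid, or along a cascade decomposition of the automaton. The induction can have exponentially many steps, and each step copies the expressions of the previous ones. Maler and Pnueli~\cite{MaP90} and Wilke~\cite{Wil99} obtained translations of counter-free DFAs into temporal logic, and hence into first-order logic, of doubly exponential size; see~\cite{BLS22,KWZ25} for recent accounts. We know of no better published bound for star-free expressions. The recent bound on the generalized star height of regular languages~\cite{OAI26} concerns a different measure, the nesting of stars.

\paragraph{Our Contribution}
We show that, over every fixed alphabet, \textsc{StarFreeTranslation} for DFAs can be solved in polynomial time, and in particular with an output of polynomial size (Theorem~\ref{thmMain}). This holds although it is PSPACE-complete to decide whether a DFA recognizes a star-free language~\cite{CH91}. For counter-free NFAs with at most $n$ states and $n$ letters, the same construction gives size $n^{O(\log n)}$. The only superpolynomial cost in that case comes from words of polynomial length.

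The main difficulty is to use a subexpression many times while writing it only once. For quantified formulas this is done with additional variables~\cite{SM73}. An expression has no variables, but it is evaluated on factors of the input, and the exact positions of the two ends of a factor can serve as two registers. We use these registers to simulate circuits, in which sharing is free (Section~\ref{secSim}). Positions can be read only relative to markers in the word, and the words without markers are handled by aperiodicity (Section~\ref{secMark}). The simulation is applied twice. Registers with logarithmically many bits are used to define registers with polynomially many bits, and these are used to evaluate products in the transition monoid (Sections~\ref{secCirc} and~\ref{secProof}).

Several ingredients are borrowed. The markers come from local symmetry breaking in the style of Cole and Vishkin~\cite{CV86} and Linial~\cite{Lin92}, and their iteration is a locally consistent parsing as in~\cite{MSU97}. Recovering a product from its $\mathcal R$- and $\mathcal L$-classes is Sch\"utzenberger's idea. The descent along chains of idempotents is in the spirit of Simon~\cite{Sim90} and Jecker~\cite{Jec21}.

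\section{Preliminaries and Definitions}
Let $\A$ be an NFA with $n$ states over $\Sigma$. For a word $w$, let $\mu(w)$ be the boolean matrix with $\mu(w)_{pq}=1$ if and only if $w$ labels a path from state $p$ to state $q$. We put $L_{pq}=\{w\mid \mu(w)_{pq}=1\}$ and $M=\mu(\Sigma^*)$. The automaton is \emph{counter-free} if the monoid $M$ is aperiodic. The minimal DFA of a star-free language is counter-free~\cite{Sch65}.

Words over the alphabet $M$ are called \emph{sequences}, and their letters are called \emph{entries}. An entry consists of $n^2$ \emph{bits}. The product of a sequence $s$ in $M$ is denoted by $\Pi(s)$.

The languages $\Sigma^*=\overline{\emptyset}$ and $\Sigma^+=\overline{\eps}$ have expressions of constant size. Reversal does not change the size of an expression, so each of our constructions has a mirror image.

We use Green's relations of $M$: $x\le_\J y$ if $x\in MyM$, $x\Jr y$ if $MxM=MyM$, $x\Rr y$ if $xM=yM$, and $x\Lr y$ if $Mx=My$.

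\begin{fact}[see \cite{Pin86}]\label{factGreen}
In a finite monoid, $xy\Jr x$ implies $xy\Rr x$, and $xy\Jr y$ implies $xy\Lr y$. The relation $\mathcal R$ is preserved by multiplication on the left, and $\mathcal L$ by multiplication on the right. If the monoid is aperiodic, then $x\Rr y$ and $x\Lr y$ together imply $x=y$.
\end{fact}

\begin{fact}\label{factMatrix}
Let $M$ be an aperiodic monoid of boolean $n\times n$ matrices.
\begin{enumerate}
  \itemsep0pt
  \item Every $x\in M$ satisfies $x^{n^2}=x^{n^2+1}$~\cite{Schw70}.
  \item Every chain $e_1>_\J e_2>_\J\cdots$ of idempotents of $M$ has at most $(n^2+n+2)/2\le n^2+1$ elements~\cite{Jec21}.
\end{enumerate}
\end{fact}
The second bound is stated in~\cite{Jec21} for the monoid of all boolean matrices. It is also shown there that the maximal length of such a chain is the largest $\ell$ for which $(\{1,\dots,\ell\},\max)$ embeds into the monoid. Hence the bound passes to submonoids.

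\begin{fact}[\cite{FW65}]\label{factFW}
If a word has least period $\tau\le Z$, then each of its factors of length at least $2Z$ has least period $\tau$.
\end{fact}

We also use two standard results of complexity theory. Every symmetric boolean function has a formula of polynomial size~\cite{Weg87}. Every predicate decidable in polynomial space is described, for each input length, by a quantified boolean formula of polynomial size~\cite{SM73}. Both kinds of formulas can be constructed in polynomial time.

\section{Size of Star-Free Expressions}\label{secSize}
We prove the following theorem.

\begin{theorem}\label{thmMain}
\leavevmode
\begin{enumerate}
  \itemsep0pt
  \item Let $\Sigma$ be a fixed alphabet. Every star-free language over $\Sigma$ recognized by a DFA with $n$ states has a star-free expression of size $n^{O(1)}$. The expression can be computed from the DFA in polynomial time.
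  \item Every language recognized by a counter-free NFA with at most $n$ states and at most $n$ letters has a star-free expression of size $n^{O(\log n)}$.
\end{enumerate}
\end{theorem}

The two parts are proved together. We fix a counter-free automaton $\A$; in the first part it is the minimal DFA. By adding isolated states with self-loops under all letters, we may assume that $\A$ has exactly $n$ states, that $n\ge|\Sigma|$, and that $n$ exceeds any given constant.

A number is \emph{polynomial} if it is $n^{O(1)}$. A language, or a predicate on words, is \emph{small} if it has a star-free expression of size $n^{O(1)}$ in the first part, and of size $n^{O(\log n)}$ in the second. A boolean formula of polynomial size applied to small predicates is small. Each lemma below loses a polynomial factor, and the applications of the lemmas are nested only to a constant depth.

A set $X$ of words is \emph{solved} if there are small languages $E_{pq}$ such that
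\[
  L_{pq}\cap X\subseteq E_{pq}\subseteq L_{pq}\qquad\text{for all states } p,q .
\]
The sets $\{\eps\}$ and $\Sigma$ are solved. A subset of a solved set is solved, and so is the union of two solved sets. The same holds for their concatenation, by the expressions $\bigcup_r E_{pr}E'_{rq}$. Our aim is to show that $\Sigma^*$ is solved.

We begin with computations in which a short suffix of the word serves as memory. A language $P$ is \emph{$g$-spaced} if $v\in P$, $vx\in P$ and $x\ne\eps$ imply $|x|>g$.

\begin{lemma}\label{lemScratch}
Let $k,\ell\ge1$ be polynomial, let $h=5k\ell$, and let $P$ be a small $2h$-spaced language. For $v\in P$, let $z^0=(1,\dots,1),z^1,\dots,z^\ell\in\{0,1\}^k$ be defined by fixed rules of the following form. Each coordinate of $z^{j}$ is a disjunction of polynomially many terms, and each term is the conjunction of a small predicate of $v$ and some coordinates of $z^{j-1}$. Then the language
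$\{vx\mid v\in P,\ |x|=h,\ z^\ell_1=1\}$
is small.
\end{lemma}
\begin{proof}
For $0\le i<h+k$, call the language $P\Sigma^i$ \emph{cell $i$}. The cells are pairwise disjoint, because $P$ is $2h$-spaced. A language $T$ \emph{stores} a predicate $\varphi$ in cell $i$ if $T\cap P\Sigma^i=\{v\in P\mid\varphi(v)\}\Sigma^i$. We start with $T=\Sigma^*$, which stores $z^0$ in cells $0,\dots,k-1$, and modify $T$ in $\ell$ stages.

In stage $j$, put $o=5k(j-1)$. The \emph{sources} are the cells $o,\dots,o+k-1$, which store $z^{j-1}$. The \emph{accumulator} is the cell $o+2k$, and the \emph{targets} are the cells $o+5k,\dots,o+6k-1$. Let $\Live$ be the union of these cells. The distances from the sources to the accumulator lie in $(k,2k]$, and those from the accumulator to the targets lie in $[3k,4k)$. Every other distance between two live cells is less than $k$ or greater than $4k$. Thus a distance $\delta$ between the accumulator and another live cell is realized by just one pair $i<i'$ of live cells. For such a $\delta$, consider
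\[
  (T\cap\Live)(\eps\cup\Sigma^{\delta}).
\]
This language stores in cell $i'$ the disjunction of the old contents of cells $i$ and $i'$, and leaves the other live cells unchanged. Indeed, suppose that a word of a live cell is extended by $\delta$ letters to a word of a live cell. The two prefixes in $P$ that define these cells differ in length by less than $h+5k\le 2h$, so they coincide.

If we complement before and after this operation, we get conjunction instead of disjunction. We can also store any small predicate $U$ in cell $i$, by passing to $(T\setminus P\Sigma^i)\cup(P\cap U)\Sigma^i$.

We first store false in the targets. For each term, we store its predicate in the accumulator, conjoin the required sources, and disjoin the result to the appropriate target. The targets then store $z^j$. After the last stage we intersect with $P\Sigma^h$. There are polynomially many operations. Each uses the previous expression exactly once and adds a small expression to it.
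\qed\end{proof}

\begin{lemma}\label{lemShort}
If $\ell$ is polynomial, then the languages $L_{pq}\cap\Sigma^\ell$ are small.
\end{lemma}
\begin{proof}
For an NFA, split the word into two halves, take the union over the middle state, and continue recursively. This gives size $n^{O(\log n)}$.

Now let $\A$ be a DFA over a fixed alphabet, and put $k=2\lceil\log_2 n\rceil$. If $\ell<64k$, there are polynomially many words of length $\ell$, and we list those in $L_{pq}$. Otherwise write the word as $vv'$ with $|v|=\lfloor\ell/2\rfloor$. Encode a state by its binary number followed by the bitwise complement of that number. No encoding dominates another, so a state can be tested by a conjunction of coordinates.

Cut $v$ into $\lceil |v|/10k\rceil$ blocks of length at most $10k$. There are polynomially many pairs consisting of a state and a possible content of a block. Hence the passage through one block is a rule of the form allowed in Lemma~\ref{lemScratch}, with $P=\Sigma^{|v|}$. We add a first rule that writes the state $p$ and a last rule that tests for a state $r$. Then $h\le|v|/2+15k\le|v'|$, so the set of words $vv'$ with $v\in L_{pr}$ is small.

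Since also $|v'|/2+15k\le|v|$, the mirror image of Lemma~\ref{lemScratch} shows that the set of words $vv'$ with $v'\in L_{rq}$ is small. (The rules may still read the blocks of $v'$ from left to right.) We intersect the two sets and take the union over $r$.
\qed\end{proof}

This is the only place where the two parts of Theorem~\ref{thmMain} differ.

\begin{lemma}\label{lemProduct}
Let $P$ be a small $n^3$-spaced language, let $\ell$ be polynomial, and let $A_1(v),\dots,A_\ell(v)$ be boolean $n\times n$ matrices whose bits are small predicates of $v\in P$. There is a number $h<n^3$, depending only on $n$ and $\ell$, such that the languages $\{vx\mid v\in P,\ |x|=h,\ (A_1(v)\cdots A_\ell(v))_{pq}=1\}$ are small.
\end{lemma}
\begin{proof}
Add identity matrices so that $\ell=n^c$ for a constant $c$. A bit of a product of $n$ matrices is computed by $n+2$ rules on vectors of length $n$: write a unit vector, multiply it by the matrices in turn, and select a coordinate. By Lemma~\ref{lemScratch}, the products of the $n^{c-1}$ groups of $n$ consecutive matrices have small bits on $P\Sigma^{h_0}$, where $h_0=5n(n+2)$. This language is again $n^3$-spaced. We apply the step $c$ times, and $h=ch_0<n^3$ since $n$ is large.
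\qed\end{proof}

\section{Markers and Words without Markers}\label{secMark}
By a \emph{code} we mean a set $F$ of nonempty words none of which is a proper factor of another. An \emph{occurrence} of $F$ in a word $w$ is an interval of positions that carries a word of $F$. Occurrences may overlap, but they cannot be nested. Hence they have distinct starts and distinct ends, and these come in the same order. A word without occurrences is \emph{$F$-free}.

The words with at least $c$ occurrences and with exactly $c$ occurrences are given by
\begin{equation}\label{eqCount}
  \Least_0=\Sigma^*,\qquad
  \Least_{c+1}=\Sigma^*(F\Sigma^*\cap\Sigma^+\Least_c),\qquad
  \Ex_c=\Least_c\setminus\Least_{c+1}.
\end{equation}
For $c\ge1$ and $U\subseteq F$, we also use the languages
\begin{equation}\label{eqAccess}
  F^{[c]}=F\Sigma^*\cap\Sigma^*F\cap\Ex_c,\qquad
  (\Ex_c\cap\Sigma^*U)\Sigma^*,\qquad
  \Sigma^*(U\Sigma^*\cap\Ex_c).
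\end{equation}
The first is a code, and its occurrences are the spans of $c$ consecutive occurrences of $F$. The other two say that the $c$-th occurrence from the left, respectively from the right, belongs to $U$. All these languages are small if $F$ and $U$ are small and $c$ is polynomial.

A code has \emph{overlap at most $\omega$} if, in every word, the $i$-th occurrence lies entirely before the $(i+\omega)$-th. Passing to a subset of $F$ does not increase the overlap, and passing to $F^{[c]}$ increases it by at most $c-1$. A code $F$ is \emph{good} if
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
  \itemsep0pt
  \item $F$ is small,
  \item the set of $F$-free words is solved,
  \item $F$ has polynomial overlap, and
  \item $F=\Sigma$, or $\Sigma^*F$ is $n^3$-spaced.
\end{enumerate}
The code $\Sigma$ is good. If $F$ is good, then the words with at most two occurrences are solved too, since deleting the first letter of each occurrence leaves at most three $F$-free factors.

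Let $w$ contain $c\ge1$ occurrences of $F$. Cutting $w$ at their starts gives a factorization $w=w_0w_1\cdots w_c$. The \emph{step sequence} of $w$ is
\[
  \sigma_F(w)=(\mu(w_1),\dots,\mu(w_{c-1}))\in M^{c-1}.
\]

\begin{lemma}\label{lemSteps}
Let $F$ be a good code.
\begin{enumerate}
  \itemsep0pt
  \item For polynomial $i$, the bits of the $i$-th entry of $\sigma_F(w)$, counted from either end, are small predicates of $w$.
  \item Let $X$ be a set of words each containing an occurrence of $F$. If the languages $\{w\in X\mid\Pi(\sigma_F(w))_{pq}=1\}$ are small, then $X$ is solved.
\end{enumerate}
\end{lemma}
\begin{proof}
The word $w_0$ is $F$-free, and every other $w_i$ is a letter followed by an $F$-free word. Let the languages $E_{pq}$ solve the set of all words of these two kinds. Bit $(p,q)$ of the $i$-th entry is $1$ if and only if the $i$-th occurrence of $F^{[2]}$ belongs to $F^{[2]}\cap E_{pq}F$. This is small by~\eqref{eqAccess}. Bits of missing entries are taken to be $0$.

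The conditions $w_0\in L_{pp'}$ and $w_c\in L_{q'q}$ are expressed by $(\Ex_1\cap E_{pp'}F)\Sigma^*$ and $\Sigma^*(F\Sigma^*\cap\Ex_1\cap E_{q'q})$. Since $\mu(w)=\mu(w_0)\,\Pi(\sigma_F(w))\,\mu(w_c)$, a union over $p'$ and $q'$ gives $L_{pq}\cap X$.
\qed\end{proof}

The next lemma places markers in a sequence by looking only at a short window. The \emph{$K$-profile} of a sequence $s$ consists of the number $\min(|s|,K+1)$ and of the first $K$ and the last $K$ entries of $s$, as far as they exist.

\begin{lemma}\label{lemSelect}
Let $Z\ge1$ be polynomial and let $W=6Z+1$. There are a set of \emph{selected windows} in $M^W$, defined by a boolean formula of polynomial size, and a polynomial number $K$ with the following properties.
\begin{enumerate}
  \itemsep0pt
  \item In every sequence, any two selected windows start more than $Z$ positions apart.
  \item If $s$ contains no selected window, then $\Pi(s)$ is the product of the first $a$ entries followed by the last $b$ entries of $s$, for a pair $a,b\le K$. The pair is determined from the $K$-profile of $s$ by boolean formulas of polynomial size.
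\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_i$ be the integer whose binary digits are the $B=(2Z+1)n^2$ bits of $s_i,\dots,s_{i+2Z}$. A \emph{test} is a residue class modulo one of the first $2ZB+1$ primes. Number the tests $1,\dots,R$; the number $R$ is polynomial. A test \emph{isolates} position $i$ if it contains $x_i$ but no $x_j$ with $0<|j-i|\le Z$. The \emph{rank} of $i$ is the number of the first test that isolates $i$, and is infinite if there is none. If $x_i$ differs from these $2Z$ numbers $x_j$, then the product of the differences has at most $2ZB$ prime divisors, so the rank of $i$ is finite.

A position is a \emph{leader} if its rank is finite and no position within distance $Z$ has a smaller rank. Whether $i$ is a leader depends only on $s_{i-2Z},\dots,s_{i+4Z}$. We select a window of length $W$ if its position $2Z+1$ is a leader. Each test is a symmetric function of the binary digits of $x_i$, once every digit is repeated as often as its weight modulo the prime. Hence selection is defined by a formula of polynomial size. Two leaders within distance $Z$ would have the same rank and be isolated by the same test, which is impossible. This proves the first property.

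Let $s$ contain no selected window. Put $K_0=(R+4)Z$ and $K=2K_0+(n^2+3)Z$. If $|s|\le K$, we take $(a,b)=(|s|,0)$. Assume that $|s|>K$, and let $s'$ be $s$ without its first $K_0$ and last $K_0$ entries. From a position of finite rank we reach a leader by fewer than $R$ moves of length at most $Z$. Thus every position $i$ of $s'$ has infinite rank, and so $s_i\cdots s_{i+2Z}$ has a period at most $Z$. Consecutive factors of this form share $2Z$ entries. By Fact~\ref{factFW} they all have the same least period $\tau$, which is then the least period of $s'$.

Let $y$ and $z$ be the prefixes of $s'$ of lengths $\tau$ and $2Z$. Then $\tau$ is also the least period of $z$, and $y$ is primitive. Therefore $z$ occurs in $s'$ exactly at the offsets divisible by $\tau$ at which it fits. Let $b$ be the least number in $[K_0+2Z,K_0+3Z)$ such that the last $b$ entries of $s$ begin with $z$. It exists since $\tau\le Z$. The sequence $s$ consists of its first $K_0$ entries, a power $y^e$, and its last $b$ entries, and $e\ge n^2$ by the choice of $K$. By Fact~\ref{factMatrix} we may take $a=K_0+n^2\tau$. Both $\tau$ and $b$ are found by comparing entries of the $K$-profile.
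\qed\end{proof}

\begin{lemma}\label{lemThin}
Let $F$ be a good code, let $Z\ge n^3$ be polynomial, and let $W=6Z+1$. There is a good code $C\subseteq F^{[W+1]}$ such that, in every word, any two occurrences of $C$ begin with occurrences of $F$ whose numbers differ by more than $Z$.
\end{lemma}
\begin{proof}
Let $C$ consist of the words $u\in F^{[W+1]}$ for which $\sigma_F(u)$ is a selected window of Lemma~\ref{lemSelect}. The stated distance property, and with it (G4), follows from that lemma. Condition (G1) follows from Lemma~\ref{lemSteps}, and (G3) is inherited from $F$.

It remains to prove (G2). If $w$ is $C$-free and contains an occurrence of $F$, then $\sigma_F(w)$ has no selected window. For each pair $(a,b)$, the set of such words $w$ for which Lemma~\ref{lemSelect} yields this pair is small, by~\eqref{eqCount} and Lemma~\ref{lemSteps}. So we need the product of the first $a$ and the last $b$ entries of $\sigma_F(w)$.

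If $F=\Sigma$, the entries are the images of all letters of $w$ but the last. Bit $(p,q)$ of the product is given by
\[
  \bigcup_r\ \bigl((L_{pr}\cap\Sigma^a)\Sigma^*\ \cap\ \Sigma^*(L_{rq}\cap\Sigma^b)\Sigma\bigr),
\]
which is small by Lemma~\ref{lemShort}. Lemma~\ref{lemSteps} then gives (G2).

Otherwise, $P=\Sigma^*F$ is $n^3$-spaced. We apply Lemma~\ref{lemProduct} to the first $a$ and the last $b$ entries of $\sigma_F(v)$, for $v\in P$. We fill them up to $2K$ matrices by identities, so that $h$ does not depend on $(a,b)$. Since $h<n^3$, appending $h$ letters to $v$ does not change the step sequence. By Lemma~\ref{lemSteps}, the $C$-free words in $P\Sigma^h$ are solved. Finally, consider any $C$-free word with at least two occurrences of $F$, and cut it $h$ letters after the end of the last but one. The first part is a $C$-free word in $P\Sigma^h$, and the second contains at most one occurrence of $F$. Thus all $C$-free words are solved.
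\qed\end{proof}

\section{Evaluation of Products by Factor Circuits}\label{secCirc}
In this section we work with sequences and allow sharing. A \emph{factor circuit} with $\nu$ variables is a list of gates. Each gate is a predicate $g(s,z)$ of a sequence $s\in M^*$ and a vector $z\in\{0,1\}^\nu$, and is one of the following:
\begin{itemize}
  \itemsep0pt
  \item a variable $z_i$, or a bit of the first entry of $s$ (false if $s$ is empty);
  \item $\neg g$, $g\vee g'$ or $\exists z_i\,g$, for earlier gates $g$ and $g'$;
  \item ``$g(s',z)$ holds for some proper prefix $s'$ of $s$'', or the same for proper suffixes, for an earlier gate $g$.
\end{itemize}
A gate whose value does not depend on $z$ is a language over $M$, and we say that the circuit \emph{computes} this language. Gates of the last kind concatenate it with $M^+$. Consequently, all the constructions in~\eqref{eqCount} and~\eqref{eqAccess}, taken over the alphabet $M$, are available in factor circuits.

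We shorten a sequence in rounds. Every round uses one of two rules for selecting windows of some length $W$.
\begin{itemize}
  \itemsep0pt
  \item \emph{Rule A} is the selection of Lemma~\ref{lemSelect} for $Z=1$, so $W=7$.
  \item \emph{Rule B} has $W=2$ and selects $(x,x')$ unless $x\Jr xx'\Jr x'$.
\end{itemize}
A round cuts the sequence in front of every selected window, replaces each piece by its product, and removes the first and the last piece. Let $s^{(t)}$ be the result of $t$ rounds applied to $s$, and let $\alpha_t(s)$ and $\beta_t(s)$ be the products of the two pieces removed from $s^{(t)}$. If there is no cut, then $s^{(t+1)}$ is empty, $\alpha_t(s)=\Pi(s^{(t)})$ and $\beta_t(s)=1$. After $m$ rounds we have
\begin{equation}\label{eqUnfold}
  \Pi(s)=\alpha_0(s)\cdots\alpha_{m-1}(s)\ \Pi(s^{(m)})\ \beta_{m-1}(s)\cdots\beta_0(s).
\end{equation}

The rounds can be described by codes $G_t\subseteq M^+$ whose words have \emph{values} in $M$. Let $G_0=M$, each entry being its own value. Given $G_t$, put
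\[
  H_t=G_t^{[W]},\qquad
  S_t=\{u\in H_t\mid \text{the values of the $W$ occurrences of $G_t$ in $u$ form a selected window}\},
\]
and $G_{t+1}=S_t^{[2]}$. The value of a word of $G_{t+1}$ is the product of the values of its occurrences of $G_t$, omitting the last $W$. By induction, $s^{(t)}$ is the sequence of values of the occurrences of $G_t$ in $s$.

\begin{lemma}\label{lemRounds}
Fix polynomially many rounds, say $m$. There is a factor circuit with polynomially many gates and variables that computes the codes $H_t$, $S_t$, $G_{t+1}$ for all $t<m$, and the languages $\{s\mid s\text{ is $G_m$-free},\ \Pi(s)_{pq}=1\}$. If all rounds use Rule A, no variables are needed.
\end{lemma}
\begin{proof}
We first check that both rules have the following property. Boolean circuits of polynomial size decide whether a window is selected, and compute the product of a sequence without selected windows from its $K$-profile, for a polynomial $K$. For Rule A this is Lemma~\ref{lemSelect}. For Rule B we allow quantifier gates in these circuits.

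Let $x_1,\dots,x_c$ contain no window selected by Rule B. By Fact~\ref{factGreen}, $x_{i}x_{i+1}\Rr x_i$, and hence $x_1\cdots x_{i+1}\Rr x_1\cdots x_i$, for all $i<c$. So the product is $\mathcal R$-equivalent to $x_1$. Symmetrically, it is $\mathcal L$-equivalent to $x_c$, and it is the only element of $M$ with these two properties. Given the matrices of the letters, Green's relations of $M$ can be decided in polynomial space, by guessing the multipliers letter by letter. The required element can be found in polynomial space by trying all matrices. Thus both tasks are described by quantified boolean formulas of polynomial size.

Suppose that the circuit already computes $G_t$ and, for each bit, the set of words of $G_t$ whose value has this bit equal to $1$. For $t=0$ this is easy, since $G_0=M^+\setminus M^+M^+$. By~\eqref{eqCount} and~\eqref{eqAccess}, polynomially many new gates give the $(K+W+1)$-profile of $s^{(t)}$, and then the codes $H_t$, $S_t$ and $G_{t+1}$.

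The profile also determines the $K$-profile of $s^{(t)}$ with its first entry, or its last $W$ entries, or both, removed. This gives all the products we need.
\begin{itemize}
  \itemsep0pt
  \item If $s\in G_{t+1}$, removing the first entry and the last $W$ entries of $s^{(t)}$ leaves no selected window. This gives the value of $s$.
  \item If $s$ is $S_t$-free, then $s^{(t)}$ has no selected window. This gives $\alpha_t(s)$.
  \item Otherwise, let $u$ and $u'$ be the shortest prefix and the shortest suffix of $s$ that contain an occurrence of $S_t$. Then $\alpha_t(s)$ is the product of $u^{(t)}$ without its last $W$ entries, and $\beta_t(s)$ is the first entry of $u'^{(t)}$ times the product of the others. These products are taken over sequences without selected windows. Their bits are passed from $u$ and $u'$ to $s$ as in~\eqref{eqAccess}, with $c=1$.
\end{itemize}
Each round therefore adds polynomially many gates and variables. If $s$ is $G_m$-free, then $s^{(m)}$ is empty, and~\eqref{eqUnfold} gives $\Pi(s)$ by polynomially many matrix multiplications.
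\qed\end{proof}

\begin{proposition}\label{propEval}
There is a factor circuit with polynomially many gates and variables that computes all the languages $\{s\in M^*\mid\Pi(s)_{pq}=1\}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemRounds}, it suffices to find polynomially many rounds after which every sequence is empty. The \emph{height} of $x\in M$ is the largest $k$ such that there are idempotents $e_1>_\J\cdots>_\J e_k\ge_\J x$. By Fact~\ref{factMatrix}, it lies between $1$ and $n^2+1$. A \emph{phase} is one round with Rule B followed by $n^2+1$ rounds with Rule A.

\begin{claim}
If all entries have height at least $k$ before a phase, then all entries have height at least $k+1$ after it.
\end{claim}
\begin{proof}
A round with Rule A multiplies at least two old entries to get a new one. Thus an entry $y$ at the end of the phase is a product $y_1\cdots y_c$ of $c\ge2^{n^2+1}\ge2|M|$ consecutive entries produced by Rule B. Two prefixes of even length have the same product $u$. Hence $uv=u$ and $y\le_\J u$, where $v$ is a product of at least two consecutive $y_i$. The element $e=v^{n^2}$ is idempotent and $ue=u$, so $y\le_\J e$.

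The factor of the original sequence that gives $v$ begins with a window $(x,x')$ selected by Rule B. Therefore $e\le_\J xx'$, and $xx'$ lies strictly below $x$ or strictly below $x'$. Both have height at least $k$, so $e$ extends a chain of $k$ idempotents.
\hfill$\diamond$\end{proof}

Consequently, no entry is left after $n^2+1$ phases.
\qed\end{proof}

\section{Simulation of Factor Circuits by Expressions}\label{secSim}
A good code $F$ has \emph{$m$-bit registers} if there are maps $\lambda$ and $\rho$, from the words containing an occurrence of $F$ to $\{0,1\}^m$, such that
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
  \itemsep0pt
  \item every bit of $\lambda$ and of $\rho$ is a small predicate;
  \item $\lambda(wv)=\lambda(w)$ and $\rho(vw)=\rho(w)$ whenever $w$ contains an occurrence;
  \item if $c\ge1$ and $w$ contains more than $c$ occurrences, then $\rho$ takes all $2^m$ values on the prefixes of $w$ with exactly $c$ occurrences, and $\lambda$ takes all $2^m$ values on the suffixes with exactly $c$ occurrences.
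\end{enumerate}

In this section, we fix a factor circuit $\Gamma$ with $N$ gates and $\nu$ variables, and a good code $F$ with overlap at most $\omega$ and with $m$-bit registers. We assume that $N$, $m$ and $\omega$ are polynomial and that
\begin{equation}\label{eqBits}
  m\ge\nu+\lceil\log_2 2N\rceil .
\end{equation}
Put $\kappa=\omega+1$, $J=4N+1$, $\Delta=J\kappa$ and $Z=\max(n^3,\Delta)$. Let $C\subseteq F^{[W+1]}$ be the good code given by Lemma~\ref{lemThin}, and write $\sigma$ for $\sigma_C$.

For $0\le j\le J$, let $X_j$ be the set of words that contain an occurrence of $C$ and in which exactly $j\kappa$ occurrences of $F$ start before the first one. Symmetrically, a word is in $Y_j$ if exactly $j\kappa$ occurrences of $F$ end after the last occurrence of $C$. These languages are small. For instance, $X_j=(\Ex_{j\kappa+W+1}\cap\Sigma^*C)\Sigma^*$, where $\Ex$ refers to $F$, because $j\kappa\le Z$ leaves no room for an earlier occurrence of $C$.

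A word is \emph{padded} if it belongs to $X_J\cap Y_J\cap F\Sigma^*\cap\Sigma^*F$. For $G\subseteq M^*$, let
\[
  \widehat G=\{u\mid u\text{ is padded and }\sigma(u)\in G\}.
\]

\begin{proposition}\label{propSim}
If $\Gamma$ computes the language $G$, then $\widehat G$ is small.
\end{proposition}
\begin{proof}
Let $\Near$ be the small language of words with at most $\kappa$ occurrences of $F$. The following claim and its mirror image describe how the ends of a factor can move.

\begin{claim}\label{claimCut}
Let $j<J$ and $u\in Y_{j+1}$.
\begin{enumerate}[label=(\alph*)]
  \itemsep0pt
  \item Let $u=u_0v$ with $u_0\in Y_j$. Then $v$ contains an occurrence of $F$. If $v\in\Near$, then $\sigma(u_0)=\sigma(u)$, and otherwise $\sigma(u_0)$ is a proper prefix of $\sigma(u)$.
  \item For every prefix $s'$ of $\sigma(u)$ and every $d\in\{0,1\}^m$, there is a prefix $u_0\in Y_j$ of $u$ with $\sigma(u_0)=s'$ and $\rho(u_0)=d$.
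\end{enumerate}
\end{claim}
\begin{proof}
(a) Suppose that $u$ has $c$ more occurrences of $F$ than $u_0$. At most $\omega$ occurrences cross the cut, so $v$ contains between $c-\omega$ and $c$ occurrences. If $u_0$ contains the last occurrence of $C$ in $u$, then $c=\kappa$, and $v$ contains between $1$ and $\kappa$ occurrences. Otherwise $c>Z+\kappa$, and $v$ contains more than $\kappa$ occurrences.

(b) Let the $(|s'|+1)$-th occurrence of $C$ in $u$ end with the $i$-th occurrence of $F$. Then $u$ has more than $i+j\kappa$ occurrences of $F$. Since $j\kappa\le Z$, every prefix with exactly $i+j\kappa$ occurrences belongs to $Y_j$ and has step sequence $s'$. Now apply (R3).
\hfill$\diamond$\end{proof}

A \emph{table} is a predicate $R(s,d)$ of $s\in M^*$ and $d\in\{0,1\}^m$. A language $T$ \emph{holds $R$ on the left at time $j$} if
\[
  u\in T\iff R(\sigma(u),\lambda(u))\qquad\text{for all }u\in X_j\cap Y_j .
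\]
It holds $R$ \emph{on the right} if the same is true with $\rho$ in place of $\lambda$. In both cases, $\overline T$ holds $\neg R$.

A \emph{prefix update} is given by two boolean formulas of polynomial size: a formula $\Lambda(d)$, and a formula $\theta(s,d,d')$ in the bits of $d$, of $d'$ and of the first entry of $s$. It turns $R$ into the table
\[
  R'(s,d)\iff\exists s'\,\exists d'\ \bigl(\theta(s,d,d')\wedge R(s',d')\bigr),
\]
where $s'$ ranges over the proper prefixes of $s$ if $\Lambda(d)$ is true, and $s'=s$ otherwise. Define the small languages
\begin{align*}
  \Theta&=\{u\mid\theta(\sigma(u),\rho(u),\lambda(u))\},\\
  \Move&=\{v\in\Near\mid\neg\Lambda(\rho(v))\}\cup\{v\notin\Near\mid\Lambda(\rho(v))\},
\end{align*}
each restricted to the words on which the maps involved are defined.

\begin{claim}\label{claimUpdate}
If $T$ holds $R$ on the left at time $j<J$, then
\[
  T'=\Near\cdot\Bigl(\bigl((T\cap X_j\cap Y_j)\cdot\Move\bigr)\cap Y_{j+1}\cap\Theta\Bigr)
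\]
holds $R'$ on the right at time $j+1$.
\end{claim}
\begin{proof}
Let $u\in X_{j+1}\cap Y_{j+1}$, and put $s=\sigma(u)$ and $d=\rho(u)$.

Suppose that $u\in T'$. Then $u=v_0u_1$ and $u_1=u_0v$, where $v_0\in\Near$, $u_1\in Y_{j+1}\cap\Theta$, $u_0\in T\cap X_j\cap Y_j$ and $v\in\Move$. The set $X_j$ is closed under extension to the right, so $u_1\in X_j$. The mirror image of Claim~\ref{claimCut}(a) gives $\sigma(u_1)=s$. By Claim~\ref{claimCut}(a) and (R2), we have $\rho(v)=\rho(u_1)=d$ and $\lambda(u_0)=\lambda(u_1)$. Put $d'=\lambda(u_0)$ and $s'=\sigma(u_0)$. Then $\theta(s,d,d')$ and $R(s',d')$ hold. By Claim~\ref{claimCut}(a) and the definition of $\Move$, the sequence $s'$ is a proper prefix of $s$ if $\Lambda(d)$ is true, and equals $s$ otherwise. Hence $R'(s,d)$ holds.

Conversely, let $s'$ and $d'$ witness $R'(s,d)$. By the mirror image of Claim~\ref{claimCut}, we can write $u=v_0u_1$ with $u_1\in X_j$, $\sigma(u_1)=s$, $\lambda(u_1)=d'$ and $v_0\in\Near$. Then $u_1\in Y_{j+1}\cap\Theta$. By Claim~\ref{claimCut}(b), we can write $u_1=u_0v$ with $u_0\in Y_j$ and $\sigma(u_0)=s'$. The word $u_0$ contains the first occurrence of $C$ in $u_1$. Hence $u_0\in X_j$ and $\lambda(u_0)=d'$, and so $u_0\in T$. Finally, $v\in\Move$ by Claim~\ref{claimCut}(a) and (R2). Thus $u\in T'$.
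\hfill$\diamond$\end{proof}

Symmetrically, a \emph{suffix update} turns a table held on the right into a table held on the left. By complementing before and after an update, we obtain a \emph{universal} update: $R'(s,d)$ holds if $R(s',d')$ holds for all admissible $s'$ and all $d'$ with $\theta(s,d,d')$. In every kind of update, the column $R(\cdot,d)$ is left unchanged if $\Lambda(d)$ is false and $\theta(s,d,d')$ says $d'=d$.

We now evaluate $\Gamma$. Add the negation of every gate and push all negations to the inputs. This gives gates $g_1,\dots,g_{2N}$. Each is a literal, a disjunction, a conjunction, or an existential or universal quantification over a variable, over proper prefixes or over proper suffixes. By~\eqref{eqBits}, we can encode the pairs $(i,z)$ with $i\le2N$ and $z\in\{0,1\}^\nu$ as register values. We start at time $0$ with $T=\Sigma^*$, which holds the constant table true on the left. For $i=1,\dots,2N$ we set the columns $(i,z)$ to $g_i(\cdot,z)$ and leave all other columns unchanged. For $d=(i,z)$, the update is as follows.
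\begin{itemize}
  \itemsep0pt
  \item If $g_i$ is a literal, $\theta$ says that $d'=d$ and that the literal is true.
  \item If $g_i$ combines $g_a$ and $g_b$, then $\theta$ says that $d'\in\{(a,z),(b,z)\}$.
  \item If $g_i$ quantifies a variable in $g_a$, then $\theta$ says that $d'=(a,z')$, where $z'$ agrees with $z$ on all other variables.
  \item If $g_i$ quantifies $g_a$ over proper prefixes or suffixes, then $\theta$ says that $d'=(a,z)$. Only in this case is $\Lambda(d)$ true.
\end{itemize}
We use the universal update for conjunctions and universal quantifications. For each gate we perform a prefix update and then a suffix update, one of the two being the identity. At time $4N$ the table contains all gates. If $g_a$ computes $G$, a last prefix update, with $\theta$ saying $d'=(a,(0,\dots,0))$, copies $G$ to every column. The intersection of the resulting language with the set of padded words is $\widehat G$.

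Each of the $J$ updates uses the previous expression exactly once and adds a small expression to it. Hence the result is small.
\qed\end{proof}

It remains to relate padded words to arbitrary words.

\begin{lemma}\label{lemPadded}
\leavevmode
\begin{enumerate}
  \itemsep0pt
  \item A word without a padded factor contains at most two occurrences of $C$. Every other word $w$ has a factorization $w=vuv'$, where $u$ is padded and contains all padded factors of $w$, and each of $v$ and $v'$ contains at most one occurrence of $C$.
  \item If $G\subseteq M^+$ is a code, then so is $\widehat G$, and its occurrences in $w$ correspond, in order, to those of $G$ in $\sigma(u)$. In particular, $\widehat{G^{[c]}}=\widehat G^{\,[c]}$.
  \item The code $\widehat M$ has polynomial overlap.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an occurrence of $C$ in $w$ \emph{usable} if at least $\Delta$ occurrences of $F$ start before it and at least $\Delta$ end after it. Since $Z\ge\Delta$, every occurrence other than the first and the last is usable. The padded factors of $w$ are obtained from the nonempty intervals of usable occurrences by adding $\Delta$ occurrences of $F$ on each side. This adds no occurrence of $C$, and it preserves the order of the starts and the order of the ends. We take for $u$ the factor obtained from all usable occurrences, and the first two statements follow. For the third, note that $\widehat M=D^{[2]}$, where $D\subseteq F^{[W+1+2\Delta]}$ is the set of padded words with a single occurrence of $C$.
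\qed\end{proof}

\section{Polynomial Bound for Counter-Free Automata}\label{secProof}
We can now prove the main theorem.

\begin{proof}[of Theorem~\ref{thmMain}]
Let $\Gamma_2$ be the circuit of Proposition~\ref{propEval}, and let $m_2$ be the least number satisfying~\eqref{eqBits} for it. Let $\Gamma_1$ be the circuit of Lemma~\ref{lemRounds} for $m_2$ rounds with Rule A, and let $m_1$ be the least number satisfying~\eqref{eqBits} for $\Gamma_1$. The number $m_2$ is polynomial. Since $\Gamma_1$ has no variables, $2^{m_1}$ is polynomial too. Both circuits are fixed before any code over $\Sigma$ is chosen.

\begin{claim}
There is a good code $F_1\ne\Sigma$ with $m_1$-bit registers.
\end{claim}
\begin{proof}
Apply Lemma~\ref{lemThin} to the code $\Sigma$ with $Z=\max(n^3,2^{m_1})$. The ends of distinct occurrences of the resulting code $F_1$ are more than $2^{m_1}$ letters apart, and so are their starts. Let $\rho(w)$ be the binary representation of the number of letters after the last occurrence if this number is less than $2^{m_1}$, and zero otherwise. Each bit of $\rho$ is a union of at most $2^{m_1}$ languages $\Sigma^*F_1\Sigma^i$. Define $\lambda$ symmetrically. Then (R1)--(R3) hold.
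\hfill$\diamond$\end{proof}

\begin{claim}
There is a good code $F_2$ with $m_2$-bit registers.
\end{claim}
\begin{proof}
We apply Section~\ref{secSim} to $F_1$ and $\Gamma_1$, and put $F_2=\widehat G_{m_2}$. By Proposition~\ref{propSim}, the codes $\widehat H_t$, $\widehat S_t$ and $\widehat G_{t+1}$ are small, with one bound for all $t<m_2$. By Lemma~\ref{lemPadded},
\[
  \widehat S_t\subseteq\widehat H_t=\widehat G_t^{\,[7]}
  \qquad\text{and}\qquad
  \widehat G_{t+1}=\widehat S_t^{\,[2]} .
\]
Thus each round increases the overlap by at most $7$, which gives (G3). Every word of $F_2$ ends with a word of $F_1$, which gives (G4).

For (G2), consider the padded words $u$ for which $\sigma(u)$ is $G_{m_2}$-free. On this set the bits of $\Pi(\sigma(u))$ are small, by Lemma~\ref{lemRounds} and Proposition~\ref{propSim}. So the set is solved, by Lemma~\ref{lemSteps} for the good code $C$. By Lemma~\ref{lemPadded}, an $F_2$-free word either has at most two occurrences of $C$, or consists of such a word $u$ between two words with at most one occurrence of $C$. Hence $F_2$ is good.

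For $t<m_2$, let bit $t$ of $\rho(w)$ be $1$ if the last occurrence of $\widehat H_t$ in $w$ belongs to $\widehat S_t$. Define $\lambda$ in the same way from the first occurrence. Condition (R1) follows from~\eqref{eqAccess}. A word of $F_2$ contains an occurrence of every $\widehat H_t$, which gives (R2).

To prove (R3), fix a word $w$. A \emph{gap} of a code is an interval $[e,e')$ of prefix lengths, where $e$ and $e'$ are the ends of two consecutive occurrences in $w$. A gap of $\widehat G_{t+1}$ is a gap of $\widehat S_t$. Rule A never selects two consecutive windows, so this gap is the union of at least two gaps of $\widehat H_t$. Bit $t$ of $\rho$ is $1$ throughout the first of them and $0$ throughout the second, and both are gaps of $\widehat G_t$. Starting from any gap of $F_2$, we can therefore prescribe the bits $m_2-1,\dots,1,0$ one after another. The argument for $\lambda$ is symmetric.
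\hfill$\diamond$\end{proof}

Finally, we apply Section~\ref{secSim} to $F_2$ and $\Gamma_2$. By Propositions~\ref{propEval} and~\ref{propSim}, the bits of $\Pi(\sigma(u))$ are small on the set of all padded words. This set is solved by Lemma~\ref{lemSteps}, and then $\Sigma^*$ is solved by Lemma~\ref{lemPadded}. Thus every $L_{pq}$ is small, and so is $L(\A)$, the union of the $L_{pq}$ over the initial states $p$ and the accepting states $q$.

All parameters used above are explicit functions of $n$. The formulas, circuits and expressions are written down directly from these parameters and the transitions of $\A$; in particular, the monoid $M$ is never enumerated. For a DFA over a fixed alphabet, the construction therefore takes polynomial time.
\qed\end{proof}

We list some consequences.
\begin{enumerate}
  \item Over a fixed alphabet, every piecewise testable language has an expression with intersection and complement of size polynomial in its minimal DFA. The bound does not depend on the least $k$ for which the language is $k$-piecewise testable. Classical regular expressions admit no such bound, since finite languages are piecewise testable and may require size $n^{\Omega(\log n)}$~\cite{GJ08}.

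  \item Over a fixed alphabet, every first-order definable language has a sentence with three variables whose size is polynomial in its minimal DFA. Indeed, a star-free expression translates into a formula $\varphi(x,y)$ of linear size describing the factor $(x,y]$, with a third, reusable variable for concatenation. The first letter of the word is handled by a case distinction, applying the theorem to the quotients of the language by the letters.

  \item If NL is contained in nonuniform $\mathrm{NC}^1$, then the bound in the second part of Theorem~\ref{thmMain} becomes polynomial. Under this assumption, the bits of a product of polynomially many boolean matrices have formulas of polynomial size. This gives Lemma~\ref{lemShort} with a polynomial bound, and the rest of the proof is unchanged. A superpolynomial lower bound for counter-free NFAs would therefore separate the two classes.
\end{enumerate}

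The exponent obtained from our proof is large, and we have made no attempt to reduce it. Aperiodicity is used in Lemma~\ref{lemSelect} and in Rule B. We do not know whether every DFA, counter-free or not, has an expression of polynomial size when the star is allowed together with complement.

\end{document}
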